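\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\bR}{\mathbf R}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\e}{\varepsilon}
\newcommand{\ball}{\mathrm{Ball}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
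\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{properties}[theorem]{Properties}
\numberwithin{equation}{section}

\title{Isomorphic ultrapowers of nonisomorphic group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue for II$_1$ factors of a theorem of Sela. For a large
class of groups $\Gamma$ acting on trees, $L(\Gamma)$ is an elementary
subfactor of $L(\Gamma*\bbF_n)$. The two factors have isomorphic
ultrapowers for each nonprincipal ultrafilter on $\bbN$, whether or not the
Continuum Hypothesis holds. This gives explicit finitely presented groups
whose factors are elementarily equivalent but not stably isomorphic.
\end{abstract}

\maketitle

\section{Introduction}

When do two separable II$_1$ factors have isomorphic ultrapowers? Farah,
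Hart and Sherman showed in \cite{FHS1} that, if the Continuum Hypothesis
fails, even the ultrapowers of a single factor vary with the ultrafilter.
If it holds, then the ultrapowers are isomorphic exactly when the factors
are elementarily equivalent (\cite{FHS2}). There are now powerful methods
for proving that factors are \emph{not} elementarily equivalent. They are
due to Boutonnet--Chifan--Ioana \cite{BCI}, Chifan--Ioana--Kunnawalkam
Elayavalli \cite{CIK} and Peterson \cite{Pe}, and for matrix ultraproducts
to Ando--Goldbring \cite{AG} and Alekseev--Thom \cite{AT2}.

Much less is known in the other direction. Every theory of a II$_1$ factor
has continuum many separable models (\cite{FHS3}), but these come from the
L\"owenheim--Skolem theorem. A factor with dense fundamental group is
elementarily equivalent to all of its amplifications. The free group
factors were long the main candidates for a less formal example, and they
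have turned out to be isomorphic (\cite{OA}).

For groups there is a rich supply of examples. The nonabelian free groups
are elementarily equivalent (\cite{Se1}, \cite{KM}), and Sela \cite{Se2}
proved that a nonelementary torsion-free hyperbolic group $\Gamma$ is
elementarily equivalent to $\Gamma*\bbZ$. See \cite{AF} for a
two-quantifier version for acylindrically hyperbolic groups. In
Theorem~\ref{T.main} we prove a result of this kind for factors. If
$\Gamma$ acts on a tree with a \emph{rigid ray} (Definition~\ref{D.ray}),
then
\[
L(\Gamma)\preceq L(\Gamma*\bbF_n)\qquad\text{and}\qquad
L(\Gamma)^\cU\cong L(\Gamma*\bbF_n)^\cU
\]
for all $1\le n\le\infty$ and all $\cU$. No set-theoretic assumption is
needed for the isomorphism.

The hypothesis holds for $A*_CB$ whenever $A$ is torsion-free, $B\neq C$,
and $A$ has infinitely many double cosets $CaC$ with
$C\cap aCa^{-1}=\{1\}$. It also holds for the noncyclic right-angled Artin
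groups whose graphs are not joins, and for many closed hyperbolic
$3$-manifold groups. A concrete case is
\[
\Gamma=\langle a,b,c,d\mid [a,b]=[b,c]=[c,d]=1\rangle .
\]
Here $L(\Gamma)$ and $L(\Gamma*\bbZ)$ have the same ultrapowers and are not
stably isomorphic (Corollary~\ref{C.examples}). We know of no earlier
explicit pair of finitely presented groups with this property. The first
factor is strongly $1$-bounded and the second is a free product, so the
first-order theory of a group factor does not detect strong
$1$-boundedness. Nor does it detect the vanishing of the first
$\ell^2$-Betti number, although by \cite{Sh2} the isomorphism class does
for finitely presented sofic groups. Our method needs a tree, and we do not
obtain the analogue of Sela's theorem for hyperbolic groups with
property~(T).

The proof constructs approximate automorphisms of a free product which
nearly fix a given finite subset of $L(\Gamma)$ and move a free generator
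into $L(\Gamma)$. On a word in $\Gamma$, the basic move inserts a small
rotation in a new free letter at each occurrence of a marked turn. This is
modelled on Brooks' counting quasimorphisms \cite{Br}. The idea that a
small flow can carry a long word to a new free generator comes from
\cite{OA}, where the flows consist of true automorphisms. Our flow is
nonlinear. Like the maps of Kalton and Peck \cite{KP}, it is generated by
an entropy. The main estimate uses Kosaki's variational formula \cite{Ko}
and is related to Petz's proof of monotonicity \cite{Pz}. Approximate
isomorphisms in the trace norm were studied for the hyperfinite factor in
\cite{AT1}; for the operator norm see \cite{Ul}.

Let us fix some notation. {\bf Throughout, $\cU$ is an arbitrary
nonprincipal ultrafilter on $\bbN$, and groups and trees are countable.}
For a tracial von Neumann algebra $(P,\tau)$ we write
$\langle x,y\rangle=\tau(y^*x)$, and $P^\cU$ is the tracial ultrapower.
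The set of \emph{self-adjoint} contractions in $P$ is denoted by
$\ball(P)$, and distances in it are measured in $\|\cdot\|_2$. The Fourier
coefficients of $x\in L^2(L(G))$ are $\hat x(g)$. Actions on trees have no
inversions. The notation $P\preceq Q$ means that every formula with
parameters in $P$ has the same value in $P$ and in $Q$. By \L o\'s' theorem
this holds if some isomorphism $P^\cU\to Q^\cU$ is the identity on $P$.
That is the only fact from logic that we need.

\section{Approximate isomorphisms}

\begin{definition}
An \emph{$\e$-matching} from $P$ to $Q$ is a set
$\cR\subseteq\ball(P)\times\ball(Q)$ which contains $(1,1)$, projects onto
both coordinates, and satisfies
\[
|\langle x,x'\rangle-\langle y,y'\rangle|\le\e
\qquad\text{for }(x,y),(x',y')\in\cR .
\]
It \emph{fixes} $x$ if $(x,x)\in\cR$.
\end{definition}

Errors add when matchings are composed. The pairs whose coordinates are
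within $\delta$ of those of a pair in $\cR$ form an
$(\e+4\delta)$-matching, which we call an \emph{enlargement} of $\cR$.

\begin{lemma}\label{L.induce}
Let $Q$ be a factor and let $\cR_n$ be $\e_n$-matchings from $P$ to $Q$,
with $\e_n\to0$. The rule $(x_n)\mapsto(y_n)$, for $(x_n,y_n)\in\cR_n$,
extends to a $*$-isomorphism or a $*$-anti-isomorphism $P^\cU\to Q^\cU$.
\end{lemma}

\begin{proof}
The rule preserves inner products, so it is a well-defined bijection of
$\ball(P^\cU)$ onto $\ball(Q^\cU)$ and extends linearly. The extension is
unital and isometric on self-adjoint elements. It is therefore an order
isomorphism, and hence a Jordan $*$-isomorphism (\cite{K2}). A Jordan
$*$-isomorphism onto a factor is multiplicative or antimultiplicative
(\cite{K1}).
\end{proof}

Fix a separable II$_1$ factor $N$. For von Neumann subalgebras
$P\subseteq Q$ of $N$, write $P\leadsto Q$ if the following holds. For all
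$\e>0$ and all finite $F\subseteq\ball(P)$ and $F'\subseteq\ball(Q)$, some
$\e$-matching from $N$ to $N$ fixes $F$ and contains, for each $y\in F'$, a
pair $(x,y)$ with $x\in P$. Composition shows that $\leadsto$ is
transitive. Enlargement shows that if $P\leadsto Q_n$ for an increasing
sequence $Q_n$ generating $N$, then $P\leadsto N$.

\begin{proposition}\label{P.intertwine}
If $P\leadsto N$, then there is an isomorphism $P^\cU\to N^\cU$ which is
the identity on~$P$.
\end{proposition}

\begin{proof}
This is an intertwining argument in the manner of Elliott. Fix $\e>0$, a
finite $F\subseteq\ball(P)$ containing $1$, and dense sequences $(a_n)$ in
$\ball(P)$ and $(b_n)$ in $\ball(N)$. We construct
$(1-2^{-n})\e$-matchings $\cR_n$ from $N$ to $N$ and increasing finite sets
$\cS_n\subseteq\cR_n\cap(P\times N)$. Let $\cR_0$ be the identity and let
$\cS_0$ be its restriction to $F$.

At stage $n$, choose $(a_n,y)$ and $(z,b_n)$ in $\cR_n$. Take a
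$2^{-n-1}\e$-matching $\cR$ which fixes $a_n$ and the first coordinates of
$\cS_n$, and which contains some $(x,z)$ with $x\in P$. Let $\cR_{n+1}$ be
$\cR$ followed by $\cR_n$, and let
$\cS_{n+1}=\cS_n\cup\{(a_n,y),(x,b_n)\}$.

The pairs in $\ball(P)\times\ball(N)$ within $\e$ of $\bigcup_n\cS_n$ form
a $5\e$-matching from $P$ to $N$ which fixes $F$. Now let $\e$ tend to $0$
and let $F$ increase to a dense set. The map given by Lemma~\ref{L.induce}
is the identity on $P$. Its existence shows that $P$ is not abelian, so it
cannot be antimultiplicative.
\end{proof}

\section{Flows}\label{S.flows}

In this section a group $G$ acts on a tree $T$, and $G$ itself, with the
action by left translation, is a set of leaves of $T$. Let $N=L(G)$. We
regard $x\in N$ as the operator on $\ell^2(G)$ with matrix
\[
x(g,h)=\hat x(g^{-1}h).
\]
It commutes with the left regular representation $\lambda$. Let $E$ be the
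set of oriented edges, and let $\bar e$ be the reverse of $e$. Let $P_e$ be
the projection of $\ell^2(G)$ onto the span of those $g$ which lie
\emph{beyond} $e$, that is, on the side of its head.

Suppose that $G$ preserves a $\sigma$-finite measure on a space $I$. We
write $\cB_I$ for the algebra of bounded measurable families
$(Z_i)_{i\in I}$ of operators on $\ell^2(G)$ such that
$Z_{gi}=\lambda(g)Z_i\lambda(g)^*$. This is the crossed product
$L^\infty(I)\rtimes G$, and it contains $N$ as the constant families. Its
canonical semifinite trace and $L^2$-norm are
\[
\Tr Z=\int_IZ_i(1,1)\,di,\qquad
\|Z\|_2^2=\int_I\sum_{h\in G}|Z_i(1,h)|^2\,di .
\]
The space $L^2(\cB_I)$ consists of the equivariant families of matrices for
which this norm is finite.

Let $\ell(g)$ be the distance from $1$ to $g$ in $T$, and put
$\partial x=([x,P_e])_{e\in E}$. Then
$\|\partial x\|_2^2=2\sum_g\ell(g)|\hat x(g)|^2$. Let $\cD$ be the
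completion of $\bbC G$ for the norm
\[
\|x\|_\cD^2=\sum_g(1+\ell(g))|\hat x(g)|^2 .
\]
Its dual $\cD^*$ is the analogous space with weight $(1+\ell)^{-1}$. By the
Leibniz rule, $N\cap\cD$ is a Banach algebra for the norm
$\|x\|+\|\partial x\|_2$.

For $b\in\bbR$, the map $x\mapsto r=(x-b-i)^{-1}$ from the self-adjoint
part of $\cD$ to $\cD$ is continuous and bounded on bounded sets. Indeed,
it is $\|\cdot\|_2$-contractive, $\|r\|\le1$, and
$\partial r=-r(\partial x)r$. This identity is clear for $x\in\bbC G$. Its
extension to $\cD$ and the continuity both follow because $N$ acts normally
on each side of $L^2(\cB_E)$.

For the rest of the section we fix a function $\cH\colon\cD\to\bbR$ with
the following properties.

\begin{properties}\label{Props}
There is a constant $C$ such that the following hold for $x,y\in\cD$,
$c\in\bbC$ and $\phi\in\bbR$.
\begin{enumerate}
\item[(H1)] $\cH(cx)=|c|^2\cH(x)$, $\cH(x+c)=\cH(x)$ and
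$\cH(x^*)=-\cH(x)$. Moreover $\cH(u)=0$ for every unitary $u\in N\cap\cD$.
\item[(H2)] $|\cH(x)-\cH(y)|\le C(\|x\|_\cD+\|y\|_\cD)\|x-y\|_\cD$, and
$\cH$ is $C^1$ on finite-dimensional subspaces of $\bbC G$.
\item[(H3)] If $x\in\bbC G$ and $x^\phi=\sum_ge^{i\phi\ell(g)}\hat x(g)g$,
then $|\cH(x^\phi)-\cH(x)|\le C|\phi|\,\|x\|_\cD^2$.
\item[(H4)] $|\cH(x+y)+\cH(x-y)-2\cH(x)-2\cH(y)|\le
C\|y\|_2^{3/2}(\|x\|_2+\|y\|_2)^{1/2}$.
\end{enumerate}
\end{properties}

The essential point in (H4) is that the bound does not involve $\ell$. For
$x\in\bbC G$, define $\nabla\cH(x)$ by
\[
\tfrac d{ds}\cH(x+sy)\big|_{s=0}=2\re\langle\nabla\cH(x),y\rangle
\qquad(y\in\bbC G).
\]
By (H2), $\|\nabla\cH(x)\|_{\cD^*}\le C\|x\|_\cD$. By (H1),
\begin{equation}\label{E.grad}
\langle\nabla\cH(x),x\rangle=\cH(x),\qquad
\langle\nabla\cH(x),1\rangle=0,\qquad
\nabla\cH(x^*)=-\nabla\cH(x)^* .
\end{equation}
We shall solve $\dot x=i\nabla\cH(x)$ up to a bounded error. Put
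\[
B(x,y)=\tfrac14\sum_{k=0}^3i^k\,\cH(x+i^ky).
\]
This function is continuous on $\cD\times\cD$. It satisfies
$B(y,x)=\overline{B(x,y)}$, $B(ix,y)=iB(x,y)$ and
$B(x^*,y^*)=-\overline{B(x,y)}$.

\begin{lemma}\label{L.dyadic}
There is a constant $L$ such that the following hold whenever $x,y\in\cD$
and $\|x\|_2,\|y\|_2\le1$.
\begin{enumerate}
\item If $s\mapsto\cH(x+sy)$ has derivative $2a$ at $0$, then
$|a-\re B(x,y)|\le L$.
\item If $x\in\bbC G$, then $|\langle\nabla\cH(x),y\rangle-B(x,y)|\le2L$.
\item If $x=x^*$, $b\in\bbR$ and $q_b(s)=(1+(s-b)^2)^{-1}$, then
$|B(x,q_b(x))|\le4L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f(s)=\cH(x+sy)-\cH(x-sy)$. Apply (H4) to the two pairs
$(x\pm sy,sy)$ and subtract. This gives $|f(2s)-2f(s)|\le4Cs^{3/2}$ for
$0<s\le1$. Summing a geometric series, we see that $2^nf(2^{-n})-f(1)$ is
bounded by a constant depending only on $C$. Finally, $f(1)=4\re B(x,y)$
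and $2^nf(2^{-n})\to4a$.

(2) For $y\in\bbC G$, apply (1) to $y$ and $iy$. The general case follows
by continuity.

(3) By continuity we may assume $x\in\bbC G$. Let $z=x-b$ and
$u=(z+i)(z-i)^{-1}$, so that $uz=z+i+iu$. In $\cD$ we have
\[
ue^{isz}=(1-s)u+isx-s(1+ib)+O(s^2).
\]
Since $\cH(ue^{isz})=0$, (H1) and (H2) give $\cH(u+isx)=O(s^2)$. Thus
$|\im B(u,x)|\le L$ by (1), and $|\im\langle\nabla\cH(x),u\rangle|\le3L$ by
(2). As $\nabla\cH(x)$ is skew-adjoint, this says that
$|\langle\nabla\cH(x),\re u\rangle|\le3L$. Now $\re u=1-2q_b(x)$, and we
conclude by \eqref{E.grad} and (2).
\end{proof}

A \emph{trajectory} is a path $x(s)$ on a compact interval which is bounded
in $\cD$, is Lipschitz in $\cD^*$, has $\|x(s)\|_2\le1$, and for almost
every $s$ satisfies
\begin{equation}\label{E.traj}
|\langle\dot x(s),y\rangle-iB(x(s),y)|\le6L
\qquad\text{for all }y\in\cD\text{ with }\|y\|_2\le1 .
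\end{equation}
If $x$ is a trajectory, then so are $ix$ and $x^*$. The constant path $1$
is a trajectory. Trajectories are $\|\cdot\|_2$-continuous, because
$\|z\|_2^2\le\|z\|_\cD\|z\|_{\cD^*}$.

\begin{lemma}\label{L.traj}
\begin{enumerate}
\item Every self-adjoint $a\in\bbC G$ with $\|a\|_2\le1$ is the value at
$0$ of a self-adjoint trajectory on $[-1,1]$.
\item If $x$ and $y$ are trajectories, then $\langle x(s),y(s)\rangle$ is
$12L$-Lipschitz in $s$.
\item If $x$ is a self-adjoint trajectory and $b\in\bbR$, then
$\tau(\arctan(x(s)-b))$ is $10L$-Lipschitz in $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose finite symmetric sets increasing to $G$, and let $Q_n$ be the
corresponding Fourier truncations.

(1) For large $n$, Peano's theorem gives a self-adjoint solution of
$\dot x_n=iQ_n\nabla\cH(x_n)$ with $x_n(0)=a$. By \eqref{E.grad} the norm
$\|x_n\|_2$ is constant, so the solution exists for all time. By (H3),
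\[
\Big|\frac d{ds}\|x_n\|_\cD^2\Big|
=\Big|\frac d{d\phi}\cH(x_n^\phi)\big|_{\phi=0}\Big|\le C\|x_n\|_\cD^2 .
\]
So on $[-1,1]$ the paths $x_n$ are uniformly bounded in $\cD$ and uniformly
Lipschitz in $\cD^*$. A subsequence converges, weakly in $\cD$ for each
$s$, to a self-adjoint path $x$ with the same bounds.

Fix $y\in\bbC G$ with $\|y\|_2\le1$. For large $n$, two applications of
Lemma~\ref{L.dyadic}(2) give
\[
|\langle\dot x_n,y\rangle-i\langle x_n,\nabla\cH(y)\rangle|\le4L .
\]
The expression inside the absolute value is linear in $x_n$. Integrating
over intervals and passing to the limit, we obtain the same inequality for
$x$ almost everywhere. A third application of Lemma~\ref{L.dyadic}(2) gives
\eqref{E.traj} for this $y$. It suffices to have done this for a countable
dense set of $y$.

(2) and (3) We have
\[
\tfrac d{ds}\langle x,y\rangle=\langle\dot x,y\rangle+
\overline{\langle\dot y,x\rangle},\qquad
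\tfrac d{ds}\tau(\arctan(x-b))=\langle\dot x,q_b(x)\rangle .
\]
The integrated forms of these identities hold for $Q_nx$ and $Q_ny$, and
they pass to the limit by dominated convergence. Now apply \eqref{E.traj}.
In the first identity the two terms involving $B$ cancel. In the second we
use Lemma~\ref{L.dyadic}(3).
\end{proof}

\begin{proposition}\label{P.flow}
Let $0<\kappa_n\to0$. For each $n$ let $x_n(s)$, $0\le s\le\kappa_n$, be a
$C^1$ path of unitaries in a finite-dimensional subspace of $\bbC G$,
with $\dot x_n=i\nabla\cH(x_n)$. Then there are $\e_n$-matchings from $N$
to $N$, with $\e_n\to0$, whose induced map on $N^\cU$ is the identity on
$N$ and sends $(x_n(0))$ to $(x_n(\kappa_n))$.
\end{proposition}

\begin{proof}
Consider the self-adjoint trajectories on $[0,\kappa_n]$ with one endpoint
in $\ball(N)$. Let $\delta_n$ be the supremum of the distances from the
other endpoint to $\ball(N)$. We claim that $\delta_n\to0$.

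Choose such a trajectory for each $n$, and let $\mu_n$ and $\nu_n$ be the
spectral distributions of its endpoints, with $\mu_n$ supported on
$[-1,1]$. The second moments are at most $1$. Within any subsequence we may
therefore assume that $\mu_n$ and $\nu_n$ converge weakly to probability
measures $\mu$ and $\nu$. By Lemma~\ref{L.traj}(3), these have the same
convolution with $\arctan$. Differentiating and taking Fourier transforms
gives $\mu=\nu$. By Lemma~\ref{L.traj}(2), the second moments of $\nu_n$
converge to that of $\nu$. Hence
\[
\int(|r|-1)_+^2\,d\nu_n(r)\le\int\big(r^2-\min(r^2,1)\big)\,d\nu_n(r)\to0,
\]
which proves the claim.

The pairs $(\re x(0),\re x(\kappa_n))$, where $x$ ranges over all
trajectories on $[0,\kappa_n]$, preserve inner products to within
$12L\kappa_n$. Let $\cR_n$ consist of the elements of $\ball(N)^2$ within
$\delta_n+1/n$ of such a pair. By Lemma~\ref{L.traj}(1) and Kaplansky's
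density theorem, $\cR_n$ projects onto both coordinates. So it is an
$\e_n$-matching, with $\e_n\to0$.

The induced map fixes each $a\in\ball(N)\cap\bbC G$, since a trajectory
through $a$ is continuous. It therefore fixes $N$. By
Lemma~\ref{L.dyadic}(2), $x_n$ and $ix_n$ are trajectories, and the last
assertion follows.
\end{proof}

\section{An entropy functional}\label{S.entropy}

\begin{definition}\label{D.ray}
Let $\Gamma$ act on a tree $T_0$. Consider a geodesic ray which starts at a
vertex $o$ and meets the orbit $\Gamma o$ infinitely often. List its
vertices in $\Gamma o$, in order, as $o=o_0,o_1,o_2,\dots$. For $k\ge1$ let
$e_k'$ and $e_k$ be the oriented edges leaving $o_k$ backwards and forwards
along the ray. The ray is \emph{rigid} if
\[
\gamma\{e_j',e_j\}=\{e_k',e_k\}\quad\text{implies}\quad\gamma=1
\]
for all $\gamma\in\Gamma$ and $j,k\ge1$. We say that $\Gamma$ \emph{has a
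rigid ray} if one of its actions on a tree does.
\end{definition}

Fix such a ray. Let $G=\Gamma*\Lambda$, where $\Lambda$ is the free product
of groups $\{1,t_k\}$ of order two, for $k\ge1$. We build a $G$-tree $T$
from disjoint copies $gT_0$, one for each coset $g\Gamma$. For each $k$ and
each coset $\{g,gt_k\}$, add a vertex joined to $go_k$ and to $gt_ko_k$.
For each $g\in G$, add a leaf $g$ joined to $go$. The normal form theorem
for free products shows that $T$ is a tree, so the notation of
\S\ref{S.flows} applies.

Call the vertices in $Go$ \emph{hubs}. An oriented edge leaving a hub is
\emph{old} if it lies in a copy of $T_0$. The \emph{new} edges are the
edges $f(g,k)$ from $go_k$ to the vertex $\{g,gt_k\}$. Let $\Omega$ be the
probability space of independent uniform signs $\alpha_e,\beta_e$, indexed
by the old edges. Put
\begin{align*}
\chi_f&=\alpha_f,&\iota_f&=1&&\text{if $f$ is old},\\
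\chi_f&=\alpha_{ge_k}\beta_{ge_k}\beta_{ge_k'},&\iota_f&=gt_kg^{-1}
&&\text{if }f=f(g,k).
\end{align*}
By rigidity, the unordered pair $\{ge_k',ge_k\}$ determines $g$ and $k$. In
particular the functions $\chi_f$ are orthonormal. Note that $\iota_f$
fixes the head of $f$.

Let $I=Go\times\Omega$. For $K\in L^2(\cB_E)$ define
$\Xi K,\Upsilon K\in L^2(\cB_I)$ by
\[
(\Xi K)_{v,\omega}=\sum_{f\text{ old or new}}\chi_f(\omega)\lambda(\iota_f)K_f,
\qquad
(\Upsilon K)_{v,\omega}=\sum_{f\text{ old}}\beta_f(\omega)K_f ,
\]
where $f$ runs over edges leaving $v$. Both maps are contractions, by
orthonormality. For $x\in\cD$ let
\[
X(x)=\Xi\,\partial x,\qquad Y(x)=\Upsilon\,\partial x .
\]

In a semifinite algebra $(\cB,\Tr)$, let $\cF$ be the ideal of elements
whose support has finite trace. For positive $\rho,\sigma\in\cF$ put
\[
S(\rho)=-\Tr(\rho\log\rho),\qquad
J(\rho,\sigma)=S(\rho)+S(\sigma)-S(\rho+\sigma),
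\]
and let $\cJ(X,Y)=J(XX^*,YY^*)$ for $X,Y\in\cF$. Lemma~\ref{L.entropy}
below extends $\cJ$ to pairs in $L^2(\cB)$. We define
\[
\Phi(x)=\cJ(X(x),Y(x)),\qquad\cH(x)=\Phi(x)-\Phi(x^*).
\]

\begin{proposition}\label{P.H}
The function $\cH$ has Properties~\ref{Props}.
\end{proposition}

We need two lemmas. First observe that $X(w)\in\cF$ for $w\in G$. Each
summand of $X(w)_{v,\omega}$ has at most one nonzero entry in each row and
column, and that entry has modulus one. Column $h$ is used only when $f$
lies on the geodesic $[hw^{-1},h]$. Row $g$ is used only when the head of
$f$ lies on $[g,gw]$. So $X(w)$ is bounded by Schur's test. Its right
support is dominated by the diagonal projection defined by
$v\in[hw^{-1},h]$, which has finite trace. The same argument applies to
$Y(w)$ and $\partial w$.

For positive $\rho,\sigma\in\cF$ let
\[
m(\rho,\sigma)=\inf_{Z\in\cB}\Big(\Tr\big((1-Z)\rho(1-Z)^*\big)+
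\Tr(Z^*\sigma Z)\Big).
\]
Part (2) of the next lemma is a form of Kosaki's formula \cite{Ko}.
Logarithms are taken on supports.

\begin{lemma}\label{L.entropy}
\begin{enumerate}
\item The function $\cJ$ is $C^1$ on finite-dimensional subspaces of
$\cF\times\cF$. Let $\rho=XX^*$, $\sigma=YY^*$ and $\Sigma=\rho+\sigma$.
The derivative at $(X,Y)$ in the direction $(\dot X,\dot Y)$ is
$2\re(\langle\dot X,\tilde X\rangle+\langle\dot Y,\tilde Y\rangle)$, where
\[
\tilde X=(\log\Sigma-\log\rho)X,\qquad\tilde Y=(\log\Sigma-\log\sigma)Y .
\]
Moreover $\|\tilde X\|_2^2+\|\tilde Y\|_2^2\le3\Tr\Sigma$. Hence $\cJ$
extends to $L^2(\cB)\times L^2(\cB)$ and is Lipschitz on bounded sets. For
scalars $c$ and unitaries $u,u'\in\cB$ we have
$\cJ(cuXu',cuYu')=|c|^2\cJ(X,Y)$.
\item For positive $\rho_1,\rho_2\in\cF$,
\[
J(\rho_1,\rho_2)=\sum_{j=1}^2\int_0^\infty\Big(m\big(\rho_j,t(\rho_1+\rho_2)\big)
-\frac t{1+t}\Tr\rho_j\Big)\frac{dt}t .
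\]
\end{enumerate}
\end{lemma}

\begin{proof}
Approximate $r\mapsto-r^2\log r^2$ in $C^1$, on a compact interval, by even
polynomials vanishing at $0$. This shows that $S(XX^*)$ is $C^1$, with
derivative $-2\re\langle\dot X,(1+\log\rho)X\rangle$. The same holds for
$Y$ and for the row $(X\ Y)$, which gives the derivative of $\cJ$. The last
identity in (1) is immediate on $\cF\times\cF$.

Let $0\le\rho\le\Sigma$ in $\cF$, and let $p$ be the support of $\Sigma$.
On $L^2(p\cB p)$, right multiplication by $\rho$ commutes with left
multiplication by $\Sigma$. Let $d\nu(a,b)$ be their joint spectral measure
at the vector $p$. Since $\log^2r\le r+1/r$ and
$\rho\Sigma^{-1}\rho\le\rho$,
\[
\|\tilde X\|_2^2=\int a\log^2(b/a)\,d\nu\le\int(b+a^2/b)\,d\nu
\le\Tr\Sigma+\Tr\rho .
\]
Together with the same bound for $\tilde Y$, this completes (1).

In the definition of $m(\rho,t\Sigma)$ we may take $Z\in p\cB p$. The
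spectral theorem then gives $m(\rho,t\Sigma)=\int\frac{tab}{a+tb}\,d\nu$.
Now
\[
\int_0^\infty\Big(\frac{tab}{a+tb}-\frac{ta}{1+t}\Big)\frac{dt}t=a\log(b/a),
\]
with an integrand of constant sign, and
$\int a\log(b/a)\,d\nu=\Tr\rho(\log\Sigma-\log\rho)$. Take $\rho=\rho_j$
and $\Sigma=\rho_1+\rho_2$, and sum over $j$, to obtain (2).
\end{proof}

For a triple $\bR=(R_0,R_1,R_2)$ in $\cF$ and $Z\in\cB$, write
\[
Z\cdot\bR=\big((1-Z)R_0,\ Z^*R_1,\ Z^*R_2\big),\qquad
m(\bR)=\inf_Z\|Z\cdot\bR\|_2^2 .
\]
Thus $m(\bR)=m(R_0R_0^*,R_1R_1^*+R_2R_2^*)$. The triples $Z\cdot\bR$ form a
real affine subspace of $L^2(\cB)^3$. A triple $\bR'$ is orthogonal to its
direction exactly when
\begin{equation}\label{E.balanced}
R_0R_0'^*=R_1'R_1^*+R_2'R_2^* .
\end{equation}
In that case Pythagoras' theorem gives, for every $Z$,
\begin{equation}\label{E.gap}
\|Z\cdot\bR\|_2^2-m(\bR)\le\|Z\cdot\bR-\bR'\|_2^2 .
\end{equation}
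The point $\bR'$ of least norm in the closure of the affine subspace
satisfies \eqref{E.balanced} and gives equality in \eqref{E.gap}.

An edge of $T$ is a \emph{source} if its tail is in $G$, and a \emph{sink}
if its head is in $G$. For a family $K$ indexed by $E$, let
$K^{\rm source}$ and $K^{\rm sink}$ be the corresponding restrictions,
extended by zero. Put
\[
H(x)=(P_exP_{\bar e})_{e\in E}.
\]
The following is the main estimate. It bounds the loss from using a single
operator for both $X$ and $Y$ by a quantity which involves only the two
ends of each word.

\begin{lemma}\label{L.key}
Let $\bH,\bX,\bY$ be the images of a triple in $\bbC G$ under $H,X,Y$. Let
$d=m(\bH^{\rm sink})-m(\bH^{\rm source})$. Then
\[
0\le\inf_{W\in\cB_I}\big(\|W\cdot\bX\|_2^2+\|W\cdot\bY\|_2^2\big)
-m(\bX)-m(\bY)\le180\,d .
\]
\end{lemma}

\begin{proof}
Only the upper bound needs proof. Write $e\to f$ if the head of $e$ is the
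tail of $f$ and $f\ne\bar e$. Then $P_e=\sum_{e\to f}P_f$ unless $e$ is a
sink, and $P_{\bar f}=\sum_{e\to f}P_{\bar e}$ unless $f$ is a source. On
the space of $K\in L^2(\cB_E)$ with $K_e=P_eK_eP_{\bar e}$, consider the
mutually adjoint operators
\[
(\Pi K)_e=\sum_{f:\,e\to f}K_fP_{\bar e},\qquad
(\Pi^*K)_f=\sum_{e:\,e\to f}P_fK_e .
\]
Counting matrix entries gives
\begin{equation}\label{E.Pi}
\|\Pi K\|_2^2=\|K\|_2^2-\|K^{\rm source}\|_2^2 .
\end{equation}
Define $(\Delta K)_f=K_{\bar f}-(\Pi^*K)_f$. If $f$ is not a source, then
$(\Delta H(x))_f=[x,P_f]$. So $\bX=\Xi\Delta\bH$ and
$\bY=\Upsilon\Delta\bH$.

\emph{Step 1: moving a minimizer along the tree.}
Let $\bH'$ be the point of least norm for $\bH$. Replacing $Z_e$ by
$P_eZ_eP_e$ does not increase $\|Z\cdot\bH\|_2$. Hence, given $\delta>0$,
there is $Z\in\cB_E$ with $Z_e=P_eZ_eP_e$ and
$\|Z\cdot\bH-\bH'\|_2\le\delta$. It also follows that
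$\bH'_e=P_e\bH'_eP_{\bar e}$.

Put $Z^{(0)}=Z$. Put $Z_e^{(r+1)}=Z_e$ if $e$ is a sink, and
$Z_e^{(r+1)}=\sum_{e\to f}Z_f^{(r)}$ otherwise. The summands have
orthogonal supports, so $Z^{(r)}\in\cB_E$. We have
\begin{equation}\label{E.recursion}
Z^{(r+1)}\cdot\bH=\Pi(Z^{(r)}\cdot\bH)+(Z\cdot\bH)^{\rm sink},
\end{equation}
and the two terms on the right are orthogonal. The minimization problem
splits over the orbits in $E$, so $Z$ is within $\delta^2$ of optimal on
the sinks. By \eqref{E.Pi},
\[
\|Z^{(1)}\cdot\bH\|_2^2=\|Z\cdot\bH\|_2^2-\|(Z\cdot\bH)^{\rm source}\|_2^2
+\|(Z\cdot\bH)^{\rm sink}\|_2^2\le m(\bH)+d+2\delta^2 .
\]
Let $\bK^{(r)}=Z^{(r)}\cdot\bH-\bH'$. Equality in \eqref{E.gap} gives
$\|\bK^{(1)}\|_2^2\le d+2\delta^2$; in particular $d\ge0$. By
\eqref{E.recursion}, $\bK^{(r+1)}-\bK^{(r)}=\Pi^r(\bK^{(1)}-\bK^{(0)})$.
Therefore
\begin{equation}\label{E.Kr}
\|\bK^{(r)}\|_2\le r(\sqrt d+4\delta)\qquad(r\ge1).
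\end{equation}

\emph{Step 2: comparison triples.}
Let $\bX'=\Xi\Delta\bH'$ and $\bY'=\Upsilon\Delta\bH'$. We check that they
satisfy \eqref{E.balanced} for $\bX$ and $\bY$. If $f$ leaves a hub $v$,
then $(\Delta K)_f=\sum_ek_{fe}K_e$, where $e$ runs over the edges entering
$v$, $k_{f\bar f}=1$, and $k_{fe}=-P_f$ otherwise. Different $e$ use
disjoint sets of columns. So, for $f$ and $f'$ leaving $v$,
\[
(\Delta K)_f(\Delta K')_{f'}^*=\sum_ek_{fe}K_eK_e'^*k_{f'e}.
\]
Apply this to the three products in \eqref{E.balanced} for $\bH$ and
$\bH'$. Multiply by $\chi_f\lambda(\iota_f)$ on the left and by
$\chi_{f'}\lambda(\iota_{f'})^*$ on the right, and sum over $f$ and $f'$.
This gives \eqref{E.balanced} for $\bX$ and $\bX'$. The computation is
justified entry by entry, since a row of an unprimed factor involves only
finitely many edges and columns, and the remaining series converges in
$L^2(\Omega)$. The argument for $\bY'$ is the same.

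\emph{Step 3: a common operator.}
For a hub $v$ let $W_v=\sum_fZ_f^{(2)}$, summed over all edges $f$ leaving
$v$. This defines an element $W\in\cB_I$ which does not depend on
$\omega$. Let $f$ be an old or new edge leaving $v$. By equivariance,
$W_v\lambda(\iota_f)=\lambda(\iota_f)W_{\iota_fv}$. If $f$ is new, then
$\iota_fv$ is the other neighbour of the head of $f$, which has degree two.
In either case $W_{\iota_fv}$ commutes with $P_f$, and
\[
W_{\iota_fv}P_{\bar f}=Z_{\bar f}^{(r)},\qquad
W_{\iota_fv}P_f=P_fZ_e^{(r')}\quad\text{whenever }e\to f .
\]
Here $(r,r')=(3,3)$ if $f$ is old, and $(r,r')=(1,5)$ if $f$ is new. It
follows that $W\cdot\bX-\bX'$ is the image under $\Xi$ of the family
\[
f\longmapsto\bK^{(r)}_{\bar f}-(\Pi^*\bK^{(r')})_f .
\]
By \eqref{E.Kr} its norm is at most $12(\sqrt d+4\delta)$. Likewise
$W\cdot\bY-\bY'=\Upsilon\Delta\bK^{(3)}$ has norm at most
$6(\sqrt d+4\delta)$. Apply \eqref{E.gap} to $\bX$ and $\bY$, and let
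$\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.H}]
Lemma~\ref{L.entropy}(1) gives (H2) and the first sentence of (H1). If $u$
is unitary, then $[u^*,P_f]=-u^*[u,P_f]u^*$. Since $u$ commutes with
$\lambda(G)$, we get $X(u^*)=-u^*X(u)u^*$ and $Y(u^*)=-u^*Y(u)u^*$. So
$\Phi(u^*)=\Phi(u)$, which completes (H1).

For (H3), let $U_v$ be the diagonal unitary with entries
$e^{i\phi\operatorname{dist}(v,g)}$. If $f$ leaves $v$, then
$[x^\phi,P_f]=U_v[x,P_f]U_v$. Hence
\[
U^*Y(x^\phi)U^*=Y(x),\qquad U^*X(x^\phi)U^*=\Xi(V\partial x),
\quad\text{where }V_f=U_{\iota_fv}^*U_v .
\]
Since $\|V_f-1\|\le2|\phi|$, Lemma~\ref{L.entropy}(1) gives the required
bound for $\Phi$. It follows for $\cH$ because
$(x^\phi)^*=(x^*)^{-\phi}$.

It remains to prove (H4). It suffices to do so for $\Phi$ on $\bbC G$.
Given $x_1,x_2\in\bbC G$, let $\rho_j=X(x_j)X(x_j)^*$ and
$\sigma_j=Y(x_j)Y(x_j)^*$. Expanding in terms of $S$ shows that
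\begin{align*}
D(x_1,x_2)&:=J(\rho_1+\rho_2,\sigma_1+\sigma_2)-\Phi(x_1)-\Phi(x_2)\\
&\phantom{:}=J(\rho_1+\sigma_1,\rho_2+\sigma_2)-J(\rho_1,\rho_2)
-J(\sigma_1,\sigma_2).
\end{align*}
Apply Lemma~\ref{L.key} to the triples $(x_j,\sqrt t\,x_1,\sqrt t\,x_2)$,
integrate against $dt/t$, and sum over $j$. By Lemma~\ref{L.entropy}(2),
\[
0\le D(x_1,x_2)\le180\,(J^{\rm sink}-J^{\rm source}).
\]
Here $J^{\rm sink}$ and $J^{\rm source}$ are the values of $J$ on the
corresponding restrictions of the pair $H(x_j)H(x_j)^*$, $j=1,2$. The trace
terms in Lemma~\ref{L.entropy}(2) cancel, as the next paragraph shows.

The sources form one free orbit and so do the sinks. We may therefore
compute at the leaf $1$, with the usual trace on $B(\ell^2(G))$. Let
$\xi_j=(x_j-\tau(x_j))\delta_1$. At the source, $H(x_j)H(x_j)^*$ is
$\xi_j\xi_j^*$. At the sink it is $\|\xi_j\|^2\delta_1\delta_1^*$. Let
$\mu_1\ge\mu_2$ be the two largest eigenvalues of
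$\xi_1\xi_1^*+\xi_2\xi_2^*$, and let $\mu=\mu_1+\mu_2$. Then
\[
J^{\rm sink}-J^{\rm source}=\mu_1\log\frac\mu{\mu_1}+\mu_2\log\frac\mu{\mu_2}
\le\mu_2\Big(1+\log\frac\mu{\mu_2}\Big)\le4\mu_2^{3/4}\mu^{1/4}.
\]
The pairs $(x+y,x-y)$ and $(\sqrt2x,\sqrt2y)$ give the same operators
$\rho_1+\rho_2$, $\sigma_1+\sigma_2$ and $\xi_1\xi_1^*+\xi_2\xi_2^*$. For
both pairs, $\mu_2\le2\|y\|_2^2$ and $\mu\le2\|x\|_2^2+2\|y\|_2^2$. Thus
\[
\Phi(x+y)+\Phi(x-y)-2\Phi(x)-2\Phi(y)=D(\sqrt2x,\sqrt2y)-D(x+y,x-y)
\]
satisfies the bound in (H4).
\end{proof}

\section{Free products}

We can now state the main result.

\begin{theorem}\label{T.main}
Suppose that $\Gamma$ has a rigid ray, and let $1\le n\le\infty$. For every
nonprincipal ultrafilter $\cU$ on $\bbN$ there is an isomorphism
\[
L(\Gamma)^\cU\longrightarrow L(\Gamma*\bbF_n)^\cU
\]
which is the identity on $L(\Gamma)$. In particular $L(\Gamma)$ is a II$_1$
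factor, and $L(\Gamma)\preceq L(\Gamma*\bbF_n)$.
\end{theorem}

The proof uses two lemmas. The first finds explicit solutions of the flow.
We keep the notation of \S\ref{S.entropy}.

\begin{lemma}\label{L.solution}
There is a continuous function $c\colon\bbR\to\bbR$, with $c(0)=\log2$,
which has the following property. Let $K\ge1$, let $h\in\Gamma$ satisfy
$ho=o_{K+1}$, and put
\[
x_\phi=e^{i\phi t_1}e^{i\phi t_2}\cdots e^{i\phi t_K}\,h\in\bbC G .
\]
Then $i\nabla\cH(x_\phi)=c(\phi)\,\frac d{d\phi}x_\phi$.
\end{lemma}

\begin{proof}
Write $x=x_\phi$ and $u_k=e^{i\phi t_k}$. For $1\le k\le K$ write
$x=x_{<k}u_kx_{>k}$. Let $p$ and $q$ range over the supports of $x_{<k}$
and $x_{>k}$, so that the support of $x$ consists of the distinct words
$pq$ and $pt_kq$.

The geodesic from the leaf $1$ to such a word $w$ follows translates of the
ray, changing copies at each letter $t_k$ of $w$. Its hubs are $o$, which
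we say has level $0$, the hub $wo$ of level $K+1$, and one or two hubs of
each level $1\le k\le K$. For $w=pq$ the hub of level $k$ is $po_k$. For
$w=pt_kq$ they are $po_k$ and $pt_ko_k$.

Fix a hub $v$. The entries of $X(x)_v$ and $Y(x)_v$ come from translates of
these geodesics which pass through $v$. Those passing through $v$ at a
level $1\le k\le K$ contribute to blocks indexed by the $g\in G$ with
$go_k=v$. The block of $(g,k)$ has
\[
\text{rows }gt_k^ap^{-1}\quad\text{and}\quad\text{columns }gt_k^bq,
\qquad a,b\in\{0,1\}.
\]
Row $gp^{-1}$ lies beyond $ge_k'$, and column $gq$ lies beyond $ge_k$. The
rows with $a=1$ and the columns with $b=1$ lie beyond $f=f(g,k)$. The
operator $\lambda(\iota_f)$ exchanges $a=0$ with $a=1$. At level $0$ the
block of $g$ has the single row $g$ and the columns $gw$. At level $K+1$ it
has the single column $gh$ and the rows $ghw^{-1}$.

Let $\pi\colon G\to\Gamma$ be the retraction. It sends the rows of the
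block of $(g,k)$ to $\pi(g)$, and the columns to $\pi(g)h$. All the $g$
which occur lie in one coset of $\Gamma$, so $\pi(g)$ determines $g$ and
then $k$. Thus distinct blocks have disjoint rows and disjoint columns.

Consider a block with $1\le k\le K$. Write $\alpha,\beta$ for the signs of
$ge_k$, write $\alpha',\beta'$ for those of $ge_k'$, and let
$\chi=\alpha\beta\beta'$. For $z=(z_0,z_1)\in\bbC^2$ put
\[
X_0(z)=\begin{pmatrix}(\alpha-\alpha')z_0-\chi z_1&-\alpha'z_1\\
\alpha z_1&\chi z_1\end{pmatrix},\qquad
Y_0(z)=\begin{pmatrix}(\beta-\beta')z_0&-\beta'z_1\\
\beta z_1&0\end{pmatrix}.
\]
Let $\Phi_\chi(z)=\bbE\,\cJ(X_0(z),Y_0(z))$, using the usual trace on
$2\times2$ matrices. Now take $z=(\cos\phi,i\sin\phi)$. The blocks of
$X(x)$ and $Y(x)$ are $X_0(z)\otimes R$ and $Y_0(z)\otimes R$, where
$R(p,q)=\hat x_{<k}(p)\hat x_{>k}(q)$ is a partial isometry of rank one. In
the notation of Lemma~\ref{L.entropy}(1), the blocks of $\tilde X$ and
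$\tilde Y$ are therefore $\tilde X_0\otimes R$ and $\tilde Y_0\otimes R$.

Let $y\in\bbC G$. When we pair $X(y)$ and $Y(y)$ with these blocks, we may
first average over all signs other than $\alpha,\alpha',\beta,\beta'$. By
rigidity, this removes every summand except those for $ge_k$, $ge_k'$ and
$f(g,k)$. The $2\times2$ submatrices indexed by $(p,q)$ then become
$X_0(\hat y(pq),\hat y(pt_kq))$ and $Y_0(\hat y(pq),\hat y(pt_kq))$. At
levels $0$ and $K+1$ only one old edge is involved, and the blocks of
$\tilde X$ and $\tilde Y$ are $\log2$ times those of $X(x)$ and $Y(x)$.
These levels contribute a multiple of $\langle y,x\rangle$.

The trace on $\cB_I$ is computed on row $1$, and each $(k,a,p)$ gives that
row for exactly one $g$. So Lemma~\ref{L.entropy}(1) yields
\[
\nabla\Phi(x)\in\sum_{k=1}^Kx_{<k}\,\nabla\Phi_\chi(z)\,x_{>k}+\bbC x,
\]
where in the $k$th term we identify $\bbC^2$ with $\bbC1+\bbC t_k$.

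For $x^*$ the same geodesics are traversed backwards. This exchanges rows
with columns and $ge_k$ with $ge_k'$, and it leaves $\chi_f$ unchanged.
After renaming the signs, we obtain the same computation with
$\chi'=\alpha'\beta\beta'$ in place of $\chi$. Hence
\[
\nabla\cH(x)\in\sum_{k=1}^Kx_{<k}\,\nabla\cH_0(z)\,x_{>k}+\bbC x,
\qquad\cH_0(z)=\Phi_\chi(z)-\Phi_{\chi'}(\bar z).
\]

Let $c(\phi)$ be the coefficient of $t_ku_k$ when $\nabla\cH_0(z)$ is
expanded in the orthonormal basis $u_k,t_ku_k$. It is continuous in $\phi$
and independent of $k$ and $K$. The vectors $x_{<k}t_ku_kx_{>k}$ are
orthonormal and orthogonal to $x$. Also
$\langle\nabla\cH(x),x\rangle=\cH(x)=0$. Therefore
\[
i\nabla\cH(x)=ic(\phi)\sum_kx_{<k}t_ku_kx_{>k}=c(\phi)\tfrac d{d\phi}x_\phi .
\]
Differentiating $\cH(x_\phi)=0$ shows that $c(\phi)$ is real.

At $z=(1,0)$, the matrices $\tilde X_0$ and $\tilde Y_0$ vanish outside the
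upper left entry. For $\tilde X_0$ this entry is
$\eta=\frac12(\log2)(1-\beta\beta')(\alpha-\alpha')$. The upper left entry
of $Y_0$ does not involve $z_1$. So
\[
c(0)=\bbE(-\chi\eta)-\bbE(-\chi'\eta)=\tfrac12\log2+\tfrac12\log2=\log2 .
\qedhere
\]
\end{proof}

Let $z_1,z_2,\dots$ be the free generators of $\bbF_\infty$. Put
$N=L(\Gamma*\bbF_\infty)$ and $M_n=L(\Gamma*\langle z_1,\dots,z_n\rangle)$.

\begin{lemma}\label{L.push}
If $\Gamma$ has a rigid ray, then $M_0\leadsto M_1$ in $N$.
\end{lemma}

\begin{proof}
By \cite{Dy}, $L(\Lambda)\cong L(\bbF_\infty)$. We use this to identify $N$
with $L(G)=M_0*L(\Lambda)$. Choose $h_K\in\Gamma$ with $h_Ko=o_{K+1}$, and
put
\[
\phi_K=K^{-1/3},\qquad v_K=e^{i\phi_Kt_1}\cdots e^{i\phi_Kt_K}.
\]
For large $K$, the function $c$ is positive on $[0,\phi_K]$. After a change
of parameter, Lemma~\ref{L.solution} gives a solution of
$\dot x=i\nabla\cH(x)$ which goes from $h_K$ to $v_Kh_K$ in time
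$\int_0^{\phi_K}d\phi/c(\phi)$. This time tends to $0$. By
Propositions~\ref{P.H} and~\ref{P.flow}, there are matchings $\cR_K$ whose
induced map fixes $N$ and sends $(h_K)$ to $(v_Kh_K)$.

Split the product $v_K$ in the middle. The two halves are free, and their
traces are at most $(\cos\phi_K)^{\lfloor K/2\rfloor}$, which tends to $0$.
Hence $\tau(v_K^j)\to0$ for every $j\ne0$. Since $L(\Lambda)$ is a factor
and $z_1$ is a Haar unitary, there are unitaries $w_K\in L(\Lambda)$ with
$\|w_Kv_Kw_K^*-z_1\|_2\to0$.

Follow $\cR_K$ by the automorphism $\mathrm{id}*\Ad w_K$. Then apply the
automorphism of $\Gamma*\bbF_\infty$ which sends $z_1$ to $z_1h_K^{-1}$ and
fixes $\Gamma$ and the other generators. The resulting matchings $\cR_K'$
induce a map $\theta$ which fixes $M_0$ and sends $(h_K)\in M_0^\cU$ to
$z_1$. By Lemma~\ref{L.induce}, $\theta(M_0^\cU)$ is a von Neumann algebra,
so it contains $M_1$. Given finite sets $F\subseteq\ball(M_0)$ and
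$F'\subseteq\ball(M_1)$ and $\e>0$, a small enlargement of $\cR_K'$
therefore has the required properties for $\cU$-many $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
The group $\Gamma*\langle z\rangle$ acts on the tree obtained from the
disjoint copies $gT_0$ by joining each $go$ to $gzo$. The stabilizer of
$T_0$ is $\Gamma$, so the given ray is still rigid. Thus
Lemma~\ref{L.push} applies to $\Gamma*\bbF_n$ for every finite $n$, and it
gives $M_n\leadsto M_{n+1}$.

It follows that $M_n\leadsto N$ for all $n\ge0$. By
Proposition~\ref{P.intertwine} there are isomorphisms
$\theta_n\colon M_n^\cU\to N^\cU$ fixing $M_n$. The required isomorphism is
$\theta_0$ when $n=\infty$, and $\theta_n^{-1}\theta_0$ otherwise.
\end{proof}

\section{Examples}

\begin{lemma}\label{L.amalgam}
Let $\Gamma=A*_CB$, with $A$ torsion-free and $B\ne C$. Suppose that $A$
has infinitely many double cosets $CaC$ with $C\cap aCa^{-1}=\{1\}$. Then
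$\Gamma$ has a rigid ray.
\end{lemma}

\begin{proof}
Choose such elements $a_k\notin C$ with $Ca_kC\ne Ca_j^{\pm1}C$ for
$j\ne k$, and choose $b\in B\setminus C$. In the Bass--Serre tree, take the
ray through $A$, $bA$, $ba_1bA$, $ba_1ba_2bA$, and so on. Its $k$th pair of
edges is a translate of the pair $\{C,a_kC\}$ at the vertex $A$. If
$a\in A$ maps $\{C,a_jC\}$ onto $\{C,a_kC\}$, then $j=k$ and
$a^2\in C\cap a_kCa_k^{-1}$. So $a=1$.
\end{proof}

This covers every free product of two nontrivial torsion-free groups. For
$\Gamma=\bbF_2$ we obtain a proof, independent of the isomorphism theorem
of \cite{OA}, that the free group factors are elementarily equivalent.

\begin{proposition}\label{P.examples}
The following groups have rigid rays.
\begin{enumerate}
\item The right-angled Artin group of a finite graph which has at least two
vertices and is not a join.
\item The fundamental group of a closed hyperbolic $3$-manifold containing
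a connected, separating, embedded, totally geodesic surface.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The complementary graph is connected. Choose a vertex $p$ whose removal
leaves it connected, and a vertex $z$ which does not commute with $p$. Let
$A$ be generated by the vertices other than $p$, and let $C$ be generated
by those among them which commute with $p$. The group is
$A*_C(C\times\langle p\rangle)$.

Let $w$ be the positive word read along a walk from $z$ to $z$ in the
complementary graph which avoids $p$ and visits every other vertex. The
double cosets $Cw^kC$, $k\ge1$, are distinguished by the exponent sum of
$z$. Suppose that $cw^k=w^kc'$, for reduced words $c,c'$ in $C$ with
$c\ne1$. Both sides are reduced, since each letter of $w^k$ other than $z$
has a noncommuting letter on either side. The two sides therefore differ
only by commutations, and $c$ and $c'$ involve the same generators. By
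connectedness, some generator $x$ occurring in $c$ fails to commute with a
generator $y$ of $A$ not occurring in $c$. The number of letters $x^{\pm1}$
before the first $y$ is unchanged by commutations. It is larger in $cw^k$
than in $w^kc'$, a contradiction. So Lemma~\ref{L.amalgam} applies.

(2) The group is $A*_CB$, where $C$ is the surface group and $A$ and $B$
are the groups of the two sides. Distinct lifts of the surface are planes
at positive distance. An element preserving two of them fixes their common
perpendicular, and is therefore trivial. The nontrivial double cosets of
$C$ in $A$, or in $B$, correspond to the oriented orthogeodesics of that
side. There are infinitely many of these (see \cite{Ba}), so
Lemma~\ref{L.amalgam} applies again.
\end{proof}

\begin{corollary}\label{C.examples}
Let $\Gamma$ be as in Proposition~\ref{P.examples}, and in case (1) assume
that the graph is connected. Then $L(\Gamma)\preceq L(\Gamma*\bbZ)$, and
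$L(\Gamma)^\cU\cong L(\Gamma*\bbZ)^\cU$ for every $\cU$. The factor
$L(\Gamma)$ is strongly $1$-bounded and $L(\Gamma*\bbZ)$ is not. In
particular they are not stably isomorphic.
\end{corollary}

\begin{proof}
The first assertion is Theorem~\ref{T.main}. The group $\Gamma$ is infinite,
finitely presented and residually finite, and its first $\ell^2$-Betti
number is zero (\cite{DL}, \cite{Do}). The factor of a finitely presented
sofic group with this last property is strongly $1$-bounded (\cite{Sh1}).
A free product of two diffuse finitely generated Connes-embeddable algebras
is not (\cite{Ju}). Finally, strong $1$-boundedness of a II$_1$ factor is
preserved by amplification (\cite{HJK}).
\end{proof}

The tree enters in two places. It makes the commutators $[x,P_e]$ square
summable, and it gives the identity \eqref{E.Pi}. We do not know whether
$L(\Gamma)\preceq L(\Gamma*\bbZ)$ for every nonelementary torsion-free
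hyperbolic group $\Gamma$.

\end{document}
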